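\documentclass{amsart}

\usepackage{amsmath,amssymb}

\renewcommand{\O}{{\mathcal O}}
\newcommand{\A}{{\mathcal A}}
\newcommand{\E}{{\mathcal E}}
\newcommand{\G}{{\mathcal G}}
\newcommand{\T}{{\mathcal T}}
\newcommand{\PB}{{\mathcal P}}
\newcommand{\PN}{{\mathbb P}}
\newcommand{\KC}{{\mathbb C}}
\newcommand{\KR}{{\mathbb R}}
\newcommand{\KQ}{{\mathbb Q}}
\newcommand{\KZ}{{\mathbb Z}}
\newcommand{\D}{{\mathbb D}^{IV}}
\newcommand{\J}{{\mathbb J}}
\newcommand{\TT}{{\mathbb T}}
\newcommand{\LS}{{\mathbb S}}
\newcommand{\LV}{{\mathbb V}}
\newcommand{\reg}{{\rm reg}}
\newcommand{\tr}{{\rm tr}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\swapnumbers
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}

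\begin{document}

\title[Log Canonical Varieties with Conformal Structure]{Log Canonical Projective Varieties with Holomorphic Conformal Structure}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section*{Introduction}

A holomorphic conformal structure is a field of nondegenerate quadratic cones in the tangent spaces of a complex manifold, the model being the hyperquadric $Q_n$ (definitions are in \S 1). Jahnke and Radloff \cite{JR2} showed that a smooth projective threefold with such a structure is $Q_3$, an \'etale quotient of an abelian threefold, or a quotient of the Lie ball $\D_3$. Many natural examples are singular, however. The Baily--Borel compactification of an orthogonal modular variety of high level has a conformal structure on its regular locus, and its cusps are log canonical. We allow such singularities, in any dimension:

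\vspace{0.2cm}

\noindent {\bf Theorem. }{\em Let $X$ be a log canonical projective variety of dimension $n \ge 3$ with a holomorphic conformal structure on $X_{\reg}$. Then $X$, together with its structure, is one of the following:
\begin{enumerate}
 \item a quasi-\'etale quotient of $Q_n$;
 \item a quasi-\'etale quotient of an abelian variety;
 \item a variety isomorphic in codimension one to the Baily--Borel compactification of $\Gamma\backslash\D_n$, where $\Gamma$ is a lattice acting freely in codimension one;
 \item a quasi-\'etale quotient of a Kuga join.
\end{enumerate}
If $X$ is klt, then {\rm (4)} does not occur, and in {\rm (3)} we have $X = \Gamma\backslash\D_n$.}

\vspace{0.2cm}

\noindent Quasi-\'etale means finite, surjective and \'etale in codimension one. For smooth threefolds this is the theorem of \cite{JR2}. A {\em Kuga join} (Definition~\ref{join}) is obtained from a certain $\PN_1$-bundle over a family of abelian varieties over a compact Shimura curve by contracting two disjoint sections. It has Kodaira dimension one and no smooth counterpart. All four types are modeled after domains in $Q_n$, so we get

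\vspace{0.2cm}

\noindent {\bf Corollary~1. }{\em On a log canonical projective variety of dimension at least three, every holomorphic conformal structure is flat.}

\vspace{0.2cm}

The first three types occur in every dimension. For the new type we have

\vspace{0.2cm}

\noindent {\bf Corollary~2. }{\em A log canonical projective variety of dimension $n \ge 3$ with a holomorphic conformal structure and $0 < \kappa(K_X) < n$ exists if and only if $n$ is even and $n \ge 6$.}

\vspace{0.2cm}

As in \cite{JR2}, the proof combines Mori theory with variations of Hodge structure (VHS). Its central part is the case $0 \le \kappa(K_X) < n$, where the fibres of the Iitaka fibration may meet the non-klt locus. We use the existence of good minimal models (Theorem~\ref{MMP}). This is classical for $n = 3$, while for $n \ge 4$ we quote it from the recent preprints \cite{OA}, \cite{HJL}. It enters only in the first sentence of \S 4.2. The Theorem fails for worse singularities (Remark~\ref{sharp}); we do not know whether Corollary~1 does.

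%%%%%%%%%%%%%%%%%%%%

\section{Preliminaries}

Varieties are complex, irreducible and normal, and $n \ge 3$ throughout. An open subset is called {\em large} if its complement is analytic of codimension at least two.

\subsection{Varieties modeled after Hyperquadrics}
The standard structure of $Q_n$ is constant on the affine chart $\KC^n$, which contains the Lie ball $\D_n$ as a bounded convex domain. We need one more domain. Fix a nondegenerate symmetric bilinear form $\la\,,\ra$ on $\KC^{n-2}$ and use coordinates $(\tau, z, w) \in \KC \times \KC^{n-2} \times \KC$ in which the structure is
\[\omega_0 = 2\,d\tau\,dw + \la dz, dz\ra.\]
Put $\J_n = \{{\rm Im}\,\tau > 0\}$. For $c \in \KC$ and an affine function $\lambda(\tau)$ with values in $\KC^{n-2}$, the {\em Heisenberg transformation}
\begin{equation} \label{heis}
 (\tau, z, w) \mapsto \big(\tau,\; z + \lambda,\; w - \la\lambda', z\ra - \tfrac12\la\lambda', \lambda\ra + c\big)
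\end{equation}
preserves $\omega_0$. The group $SL(2, \KR)$ acts by
\begin{equation} \label{sl2}
 (\tau, z, w) \mapsto \Big(\frac{a\tau+b}{c\tau+d},\; \frac{z}{c\tau+d},\; w + \frac{c\la z, z\ra}{2(c\tau+d)}\Big),
\end{equation}
which multiplies $\omega_0$ by $(c\tau+d)^{-2}$. Together with $O(n-2, \KC)$ these maps generate the {\em Jacobi group}.

\begin{definition} \label{join}
Let $\Gamma$ be a subgroup of the Jacobi group acting freely and properly discontinuously on $\J_n$, and put $M = \Gamma\backslash\J_n$. Assume that the projections to $(\tau, z)$ and to $\tau$ induce maps $M \to \A \to B$, where $B$ is a compact curve, $\A \to B$ is a smooth projective family of abelian varieties, and $M \to \A$ is a principal $\KC^*$-bundle. Let $\bar M = M \cup E_0 \cup E_\infty$ be the associated $\PN_1$-bundle. A {\em Kuga join} is a projective variety $X$ over $B$ with a birational $B$-morphism $\bar M \to X$ which embeds $M$ as a large open subset.
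\end{definition}

The divisor $K_{\bar M} + E_0 + E_\infty$ is the pull-back of $K_{\A}$, hence of an ample divisor on $B$. So a Kuga join is log canonical but not klt, and $\kappa(K_X) = 1$. Examples are constructed in \S 5.

\subsection{Holomorphic Conformal Structures}
A {\em holomorphic conformal structure} on a variety $X$ is an everywhere nondegenerate form
\[\omega \in H^0(X_{\reg}, S^2\Omega^1_X \otimes L),\]
where $L$ is a line bundle on $X_{\reg}$. Then $L^{\otimes n} \simeq \O(-2K_X)$. If $g$ is a local representative of $\omega$ and $n$ divides $r$, the tensor
\begin{equation} \label{tensor}
 u = g^{\otimes r}/(\det g)^{r/n} \in H^0\big(X_{\reg}, (\Omega_X^1)^{\otimes 2r} \otimes \O(-\tfrac{2r}{n}K_X)\big)
\end{equation}
does not depend on $g$. For projective $X$ it is algebraic by normality, hence so is the structure. A conformal structure on a large open subset extends to $X_{\reg}$. It therefore passes to quasi-\'etale covers, and to the target of any {\em birational contraction}, that is, a birational map whose inverse contracts no divisor.

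The normal Cartan connection \cite{CS} gives a bundle of Lie algebras $\G$ on $X_{\reg}$, with fibre $\mathfrak{so}(n+2)$ and a holomorphic connection $\nabla$. It has a filtration $\Omega^1_X = \G^1 \subset \G^0 \subset \G$ with quotients $\G^0/\G^1 = \mathfrak{co}(T_X)$ and $\G/\G^0 = T_X$. For $v \in T_X$ and a local section $\xi$ of $\G^1$ one has
\begin{equation} \label{bracket}
 \pm\nabla_v\xi \equiv \xi(v)\,{\rm id} + \xi \otimes v - g(v, \cdot) \otimes g^{-1}(\xi) \mod \G^1.
\end{equation}
The structure is {\em flat}, i.e., locally isomorphic to that of $Q_n$, exactly when $\nabla$ is flat. It then has a holonomy group $\Gamma \subset {\rm Aut}(Q_n)$, and a developing map to $Q_n$ defined on the holonomy cover of $X_{\reg}$. Flatness and $\Gamma$ can be read off from any Zariski open subset.

\begin{lemma} \label{killing}
The germs of conformal vector fields form a local system on $X_{\reg}$. A nonzero conformal vector field does not vanish along a divisor.
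\end{lemma}

\begin{proof}
The first claim is the extension theorem of Nomizu and Amores \cite{Am}. For $n \ge 3$ the algebra $\mathfrak{co}(n)$ has no element of rank one. So if a conformal field vanishes along a divisor, then its first derivative vanishes there, and then also its second derivative. A conformal field is determined by its $2$-jet at one point.
\end{proof}

\begin{lemma} \label{recog}
Let $X$ be projective, with a flat conformal structure and holonomy group $\Gamma$.
\begin{enumerate}
\item[(a)] If $\Gamma$ is finite, then $X$ is a quasi-\'etale quotient of $Q_n$.
\item[(b)] If $X$ is conformally birational to a quasi-\'etale quotient of an abelian variety $A$, then $X$ is such a quotient itself.
\item[(c)] Let $\Omega$ be $\D_n$ or $\J_n$. If $\Gamma$ acts properly discontinuously on $\Omega$ and the developing map embeds a dense open subset of $X_{\reg}$ into $\Gamma\backslash\Omega$, then it embeds all of $X_{\reg}$.
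\end{enumerate}
\end{lemma}

\begin{proof}
(a) On the quasi-\'etale cover $\tilde X$ with trivial holonomy, the vector fields of $Q_n$ integrate to an action of ${\rm Spin}(n+2, \KC)$. The developing map $\tilde X_{\reg} \to Q_n$ is \'etale and equivariant. Hence it is a covering, and so an isomorphism.

(b) The lattice of $A$ has finite index in $\Gamma$ and defines a quasi-\'etale cover $\tilde X$ birational to $A$. By Lemma~\ref{killing} the translation fields extend to $\tilde X$. So $A \dashrightarrow \tilde X$ is equivariant for the transitive action of $\KC^n$ on $A$, and it is an isomorphism.

(c) The developing map is a local isomorphism which is injective on a dense open subset of the holonomy cover, so it is injective. Its image lies in the interior of the closure of $\Omega$ in $Q_n$, and this interior is $\Omega$. For $\J_n$, note that $\tau$ has a pole along the divisor $Q_n \setminus \KC^n$.
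\end{proof}

\subsection{Known Results}
For manifolds, the three standard types are known to be the only ones under each of the following assumptions: K\"ahler--Einstein (Kobayashi and Ochiai \cite{KO}), projective with $K_X$ not nef (Ye \cite{Ye}, see also \cite{HM}), projective of dimension three \cite{JR2}, projective and flat \cite{JR3}, and projective of general type (\cite{JR2}, see also \cite{Mc}). Graf and Patel \cite{GP} uniformize klt varieties with $K_X$ ample which carry a tensor like (\ref{tensor}). Corr\^ea and Massarenti \cite{CM} study logarithmic conformal structures on log smooth pairs whose log canonical divisor is not nef or, under further hypotheses, numerically trivial. They also discuss contractions of the boundary.

We borrow several ideas. Section~2.1 is patterned on the extension theorems of \cite{GKKP}. The lifting of logarithmic vector fields in Proposition~\ref{toric} is used in the same way by Bergner \cite{Be}. The normal form (\ref{wave}) is Brinkmann's form of a plane wave, and Lemma~\ref{bochner} follows the Bochner technique of \cite{Gu} and \cite{GP}. The families of false elliptic curves used in \S 5 appear in \cite{JR1} as threefolds with a projective connection.

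\begin{theorem}[Minimal models] \label{MMP}
A log canonical projective variety $X$ has a birational contraction onto a log canonical projective variety $X'$ such that either $K_{X'}$ is semiample, or there is a fibration $X' \to B$ with $\dim B < \dim X'$ and $-K_{X'}$ relatively ample.
\end{theorem}

By \cite{HH} this holds if $K_X$ is not pseudoeffective, and otherwise it follows from the existence of a good minimal model. The latter is classical in dimension three, where log abundance is due to Keel, Matsuki and McKernan \cite{KMM}. In general it is \cite[Theorem~11.1]{OA}, with a second proof in \cite[Theorem~1.1]{HJL}.

%%%%%

\section{Logarithmic Extension and Atiyah Classes}

Let $X$ be quasi-projective and log canonical, with an algebraic conformal structure. Let $\pi: (Y, E) \to X$ be a {\em dlt model} \cite{KK}. This means that $\pi$ is projective and birational, $Y$ is $\KQ$-factorial, $E = \sum E_i$ is the sum of all exceptional prime divisors, $(Y, E)$ is dlt, and
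\[K_Y + E = \pi^*K_X.\]
On an open subset $Y_0$ whose complement has codimension at least three, $(Y, E)$ is locally a quasi-\'etale quotient of a simple normal crossing pair \cite[\S 9]{GKKP}. We view $Y_0$ as an orbifold, with the vector bundle $\T = T_Y(-\log E)$. Degrees are taken with respect to a fixed ample divisor $H$ on $Y$. Let $G_i$ be a connected component of a general fibre of $E_i \to \pi(E_i)$.

\subsection{Extension to a dlt Model}

\begin{lemma} \label{semistable}
Let $G$ be a component of a general fibre of a projective morphism defined on $Y$ or on some $E_i$. Assume $\dim G > 0$ and $(K_Y+E)|_G \equiv 0$. Then all tensor powers of $\T^*|_G$ are semistable of degree zero.
\end{lemma}

\begin{proof}
The set $G \cap Y_0$ is large in $G$. Adjunction gives a log canonical pair $(G, \Delta_G)$ with $K_G + \Delta_G \equiv 0$. The coefficients of $\Delta_G$ are $1$ along the other components of $E$, and $1 - 1/l$ along divisors with isotropy of order $l$. The bundle $\T^*|_G$ is an iterated extension of the orbifold cotangent bundle of $(G, \Delta_G)$ and of trivial bundles, which come from the conormal bundle of the fibre and from the residue along $E_i$. By Campana and P\u{a}un \cite{CP}, quotients of tensor powers of the orbifold cotangent bundle have nonnegative degree whenever the log canonical divisor is pseudoeffective. (Apply this on a log resolution, adding all exceptional divisors to the boundary.) The total degree is zero, and the claim follows.
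\end{proof}

\begin{lemma} \label{negativity}
Let $D = \sum d_iE_i$. If $\deg D|_{G_i} \ge 0$ for all $i$, then $D \le 0$.
\end{lemma}

\begin{proof}
Suppose the positive part $D^+$ of $D$ is nonzero, and let $d = \dim\pi(D^+)$. Cut $Y$ by $d$ general hyperplanes from $X$ and $n-2-d$ general divisors in a multiple of $H$. On the resulting surface, $D^+$ is a nonzero exceptional curve, so it is negative on one of its components. Then so is $D$. That component is a complete intersection curve in some $G_i$, a contradiction.
\end{proof}

\begin{proposition} \label{logext}
On $Y_0$, the conformal structure is locally represented by nondegenerate forms on $\T$.
\end{proposition}

\begin{proof}
Choose $r$ in (\ref{tensor}) such that $\frac{2r}{n}K_X$ is Cartier, and view $u$ as a rational section of $(\T^*)^{\otimes 2r} \otimes \pi^*\O(-\frac{2r}{n}K_X)$. At the generic point of $E_i$, scale $g$ to be regular and nonzero as a form on $\T$. Then $u$ has a pole of exact order $d_i = \frac rn\,{\rm ord}_{E_i}\det g \ge 0$. With $D = \sum d_iE_i$, the leading term of $u$ is a nonzero map
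\[\O(-D)|_{G_i} \longrightarrow (\T^*)^{\otimes 2r}|_{G_i}.\]
Lemma~\ref{semistable} gives $\deg D|_{G_i} \ge 0$, and Lemma~\ref{negativity} gives $D = 0$. So the form is nondegenerate in codimension one, hence everywhere on the smooth orbifold charts.
\end{proof}

\subsection{The Second Chern Class of a Fibre}

\begin{proposition} \label{chtwo}
Let $X$ be projective and let $f: X \to B$ be a fibration such that a multiple of $K_X$ is a pull-back. Let $F$ be a general fibre of $Y \to B$, of dimension $m \ge 2$. Then the orbifold Chern character satisfies
\[{\rm ch}_2\big(T_F(-\log E|_F)\big) \cdot H^{m-2} = 0.\]
\end{proposition}

\begin{proof}
Near $F$ a multiple of $K_Y+E$ is trivial. Normalizing $\det g$ by a trivialization determines the local forms $g$ of Proposition~\ref{logext} up to constants. Their Levi-Civita connections therefore glue. The Koszul formula, applied to logarithmic vector fields, shows that the result is a connection on $\T$ with logarithmic poles along $E$. Let $R_i$ be its residues.

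The normal bundle of $F$ is trivial, so it suffices to treat $\T|_F$. Let $S \subset F \cap Y_0$ be a general complete intersection surface, and put $C_i = S \cap E_i$. Let $\Theta$ be the curvature of a hermitian metric on $\T|_S$, so that $\Theta$ represents the Atiyah class \cite{At}. The difference $\alpha$ of the Chern connection and the logarithmic connection is a $(1,0)$-form with $\bar\partial\alpha = \Theta$ outside the $C_i$. Stokes' theorem for $\tr(\alpha \wedge \Theta)$ gives
\[\int_S \tr(\Theta \wedge \Theta) = \pm 2\pi\sqrt{-1}\,\sum_i \int_{C_i} \tr(R_i\Theta).\]
On a component of $E_i \cap F$ the eigenvalues $\lambda$ of $R_i$ are constant. Its contribution to the right hand side is a multiple of $\sum \lambda \deg \T_\lambda$, where the $\T_\lambda$ are the generalized eigenbundles. They are direct summands of a semistable bundle of degree zero (Lemma~\ref{semistable}), so they have degree zero.
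\end{proof}

%%%%

\section{Abundant Varieties}

In this section $X$ is projective and log canonical with a conformal structure, $K_X$ is semiample, and
\[f: X \longrightarrow B\]
is the Iitaka fibration. We write $\kappa = \dim B$. These assumptions pass to quasi-\'etale covers.

\subsection{The General Fibre}

\begin{proposition} \label{toric}
Let $\kappa < n$. Then there are an \'etale map $B' \to B_{\reg}$, a smooth family of abelian varieties $\A' \to B'$, a principal bundle $\PB \to \A'$ under a torus $\TT = (\KC^*)^k$ with $k \ge 0$, a smooth projective toric variety $\Sigma$, and a generically finite $B$-morphism
\[\mu: Z = \PB \times^{\TT} \Sigma \longrightarrow X\]
with the following properties. In the Stein factorization $Z \to X_1 \to X \times_B B'$ the second map is quasi-\'etale, and the exceptional divisors of the first are exactly the components of $\partial Z = Z \setminus \PB$. The form $\mu^*\omega$ is nondegenerate on $T_Z(-\log\partial Z)$.
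\end{proposition}

\begin{proof}
Let $F$ be a general fibre of a dlt model $Y \to B$. If $F$ is a curve, then it misses $E$ and is elliptic. Otherwise $F$ is klt, and $T_F(-\log E|_F)$ is semistable with $c_1 \equiv 0$ and ${\rm ch}_2 \cdot H^{m-2} = 0$. By Lu and Taji \cite{LT}, a reflexive sheaf with these properties becomes locally free and flat on a quasi-\'etale cover $(\tilde F, \tilde E)$.

Let $p: F' \to \tilde F$ be a functorial log resolution, and let $E'$ be the union of $p^{-1}(\tilde E)$ and the exceptional locus. Logarithmic vector fields lift \cite[\S 4]{GKK}, so we have a map
\[p^*T_{\tilde F}(-\log\tilde E) \longrightarrow T_{F'}(-\log E').\]
Along an exceptional divisor, the order of its determinant is minus the log discrepancy. As $(\tilde F, \tilde E)$ is log canonical, the map is an isomorphism. So $T_{F'}(-\log E')$ has vanishing Chern classes. It is semistable by \cite{CP}, hence numerically flat \cite{Si}. By Druel and Lo Bianco \cite[Corollary~1.7]{DLB}, a log smooth pair with numerically flat logarithmic tangent bundle is a toric fibre bundle over an \'etale quotient of an abelian variety. After an \'etale cover, the base is abelian and the structure group is the torus.

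Now apply this to the geometric generic fibre and spread it out. The last assertion is Proposition~\ref{logext} for the dlt model $(Z, \partial Z) \to X_1$.
\end{proof}

From now on $F$ denotes a general fibre of $Z \to B'$, and $F \to A$ is its projection to the abelian variety. The bundle $W = T_Z(-\log\partial Z)|_F$ has a filtration whose quotients are trivial bundles with fibres $\mathfrak t = {\rm Lie}\,\TT$, $T_A$ and $T_{B'}$. The line bundle $L|_F$ is torsion, and $W \simeq W^* \otimes L$ has a nonzero section, so $L|_F$ is trivial. Thus $\omega$ gives a nondegenerate $g \in H^0(F, S^2W^*)$. It is $\TT$-invariant, because $\TT$ is reductive and acts trivially on the sections of the graded pieces.

Suppose that $\kappa = 0$ or $k = 0$. Then $W$ is an extension of two trivial bundles. Its $\bar\partial$-operator is $\bar\partial + \nu$, where $\nu$ is a constant $(0,1)$-form on $A$ with nilpotent values. By Fourier expansion, holomorphic sections of $S^2W^*$ are constant and are killed by $\nu$. Hence
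\begin{equation} \label{skew}
 \nu(\bar v) \mbox{ is skew symmetric with respect to $g$, for all } v \in T_A.
\end{equation}

The next lemma expresses the fact that the boundary is contracted.

\begin{lemma} \label{polytope}
Let $k > 0$, and let $h$ be the $\mathfrak t$-valued hermitian form on $T_A$ representing the Chern class of $\PB|_A$. Then there is $v \in T_A$ such that $h(\cdot, v): T_A \to \mathfrak t$ has rank one.
\end{lemma}

\begin{proof}
Let $H_F$ be the pull-back to $F$ of an ample line bundle on $X$. It is nef and big, but it is not big on any boundary component. Its restriction to $\Sigma$ defines a $k$-dimensional polytope $\Delta \subset \mathfrak t^*_{\KR}$, and
\[H^0(F, H_F^{\otimes l}) = \bigoplus\nolimits_{\chi \in l\Delta} H^0(A, N^{\otimes l} \otimes P_\chi).\]
Here $N$ is a line bundle on $A$, and $P_\chi$ is associated with $\PB$ and the character $\chi$. The same formula holds for a facet $\sigma$ of $\Delta$ and the corresponding boundary component.

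For $s \in \Delta$ consider the hermitian form $h_s = c_1(N) + s \circ h$. At a vertex it is the class of $H_F$ on a section of $F \to A$, so $h_s \ge 0$ on $\Delta$. Counting sections, we see that $h_s$ is positive definite for some $s \in \Delta$, and degenerate for all $s$ in the relative interior of a facet $\sigma$. Pick such an $s \in \sigma$ and $v \ne 0$ in the kernel of $h_s$. The function $s' \mapsto h_{s'}(v, v)$ is affine and nonnegative, so it vanishes on $\sigma$. Thus $v \in \ker h_{s'}$ for all $s' \in \sigma$, and $h(\cdot, v)$ takes values in the line perpendicular to $\sigma$. It is nonzero, since $h_{s'}(v, v) > 0$ for some $s' \in \Delta$.
\end{proof}

\begin{corollary} \label{kappa0}
If $\kappa = 0$, then $X$ is a quasi-\'etale quotient of an abelian variety with a constant conformal structure.
\end{corollary}

\begin{proof}
Here $W$ is the Atiyah extension of $\PB$, so $\nu(\bar v)$ is a fixed nonzero multiple of $h(\cdot, v)$. A skew symmetric map has even rank. By (\ref{skew}) and Lemma~\ref{polytope} we get $k = 0$. So $A \to X_1$ is a birational morphism from an abelian variety, hence an isomorphism.
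\end{proof}

\subsection{Intermediate Kodaira Dimension}
Assume $0 < \kappa < n$. We shall replace $X$ several times by a quasi-\'etale cover, and each time we choose $Z$ anew.

\begin{lemma} \label{field}
We have $\kappa = 1$ and $k = 1$. After a quasi-\'etale cover, $B$ has genus at least two, all fibres of $f$ are generically reduced, $L = f^*T_B$, and a generator of $\mathfrak t$ descends to a conformal vector field $e$ on $X$ with
\[\omega(e, \cdot) = df.\]
\end{lemma}

\begin{proof}
First let $k = 0$. Then $\nu$ is the Kodaira--Spencer map. A polarization identifies $\overline{T_A}$ with $T_A^*$ and turns $\nu$ into a map $W \to T_{B'} \to S^2T_A$, written $y \mapsto \nu_y$. The trilinear form
\[(x, y, z) \mapsto \nu_y\big(g(x, \cdot), g(z, \cdot)\big)\]
on $W$ is symmetric in $x, z$. By (\ref{skew}) it is skew symmetric in $y, z$, so it is zero. Hence $\A'$ is isotrivial, and we may assume it is a product. The translations then preserve $\omega$.

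Put $\mathfrak z = T_A$ if $k = 0$, and $\mathfrak z = \mathfrak t$ if $k > 0$. This is a nonzero space of conformal vector fields on $Z$. By Lemma~\ref{killing} they define fields with finite monodromy on all of $X_{\reg}$. After a quasi-\'etale cover they are vector fields on $X$.

Let $v \ne 0$ be any conformal vector field on $X$, and put $\xi = \omega(v, \cdot)$. We use Bogomolov's covering argument. For suitable $r$, the bundle $L^{\otimes -r}$ is the pull-back of a very ample bundle on $B$. Let $s_0, s_1$ be two of its sections. The forms $s_i^{1/r}\xi$ are single valued on a smooth projective generically finite cover of $X$. There they have at most logarithmic poles, since reflexive forms on log canonical varieties extend with logarithmic poles to resolutions \cite{GKKP}. (Apply this to local index one covers of $L$.) So both forms are closed, which gives $d(s_1/s_0) \wedge \xi = 0$. Hence $B$ is a curve and $\xi$ is proportional to $df$.

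Any two such fields $v$ are therefore pointwise proportional, and by Lemma~\ref{killing} the factor is constant. So $\dim\mathfrak z = 1$. Since $\dim F = n-1 \ge 2$, this excludes $k = 0$, and $k = 1$.

Let $e$ span $\mathfrak z$. By Lemma~\ref{killing}, $\omega(e, \cdot)$ identifies $L^{-1}$ with the saturation of $f^*K_B$ in $\Omega^1_X$. This saturation is $f^*K_B + \sum (m_D - 1)D$, where $D$ runs over the components of fibres and $m_D$ is the multiplicity. As a $\KQ$-divisor it is a pull-back, so all components of one fibre have the same multiplicity. These multiplicities make $B$ a hyperbolic orbifold curve. Base change to a smooth finite orbifold cover of it is quasi-\'etale on $X$ and removes them.
\end{proof}

Let $\tau$ be a local uniformizing coordinate on $B$, with values in the upper half plane. Let $g$ be the representative of $\omega$ with $g(e, \cdot) = d\tau$. We define a local system $\mathfrak n$ on $X_{\reg}$. It consists of the conformal fields $v$ with
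\[d\tau(v) = 0, \qquad [e, v] = 0, \qquad d\tau \wedge d\big(g(v, \cdot)\big) = 0.\]
These conditions do not depend on the choice of $\tau$. Put $\LS = \mathfrak n/\KC e$.

\begin{lemma} \label{flat}
After a further quasi-\'etale cover, $\LS$ is the pull-back of a polarized $\KZ$-VHS of weight one on $B$, whose Kodaira--Spencer map is everywhere an isomorphism. Over $B'$ it is the homology of $\A'$. Over a small disc in $B'$, the universal cover of $\PB$ has coordinates $(\tau, z, w)$ in which $g = \omega_0$, $e = \partial_w$, and the deck transformations have the form {\rm (\ref{heis})}.
\end{lemma}

\begin{proof}
{\em Step 1: a normal form.} Choose coordinates $(\tau, z, w)$ on the universal cover such that $e = \partial_w$ and the deck transformations are
\[(\tau, z, w) \mapsto \big(\tau,\; z + \lambda(\tau),\; w + a(\tau, z)\big),\]
where $\lambda$ runs over the periods of $\A'$. Then $g = 2\,d\tau\,(dw + \beta) + q + \gamma\,d\tau^2$. Here $\beta$ is linear and $q$ is quadratic in $dz$, and no coefficient depends on $w$. The form $q$ is nondegenerate and periodic in $z$. After a linear change of $z$, depending on $\tau$, we have $q = \la dz, dz\ra$. Invariance of $g$ gives
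\[d_za + \beta(z+\lambda) - \beta(z) + \la\lambda', dz\ra = 0.\]
So $d_z\beta$ is periodic, hence constant in $z$. We remove it by a substitution $z \mapsto O(\tau)z$, where the orthogonal matrix $O$ solves a linear differential equation. Then $\beta$ is $d_z$-exact and can be absorbed in $dw$. Now $\beta = 0$, and invariance says
\[d_za = -\la\lambda', dz\ra, \qquad 2\,\partial_\tau a + \la\lambda', \lambda'\ra + \gamma(z+\lambda) - \gamma(z) = 0.\]
Thus the Hessian of $\gamma$ in $z$ is periodic, and $\gamma$ is a polynomial of degree at most two in $z$. A suitable substitution $z \mapsto z + \zeta(\tau)$, $w \mapsto w - \la\zeta', z\ra + c(\tau)$ removes its linear and constant terms. We arrive at
\begin{equation} \label{wave}
 g = 2\,d\tau\,dw + \la dz, dz\ra + \la\Psi(\tau)z, z\ra\,d\tau^2
\end{equation}
with $\Psi$ symmetric. The invariance equations now say that $\lambda'' = \Psi\lambda$ and that the deck transformations are given by the formula (\ref{heis}).

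A field $v \in \mathfrak n$ preserves $e$ and $\tau$, so it is a Killing field of $g$. At any point of $X_{\reg}$ with $e \ne 0$ we therefore have an injection
\begin{equation} \label{jet}
 \mathfrak n \longrightarrow e^\perp \oplus \{d\tau \wedge \xi \mid \xi(e) = 0\}, \qquad v \mapsto \big(v,\; d(g(v, \cdot))\big).
\end{equation}
The target has dimension $2n-3$. On the other hand $\mathfrak n$ contains $e$ and the fields
\[v_\lambda = \lambda \cdot \partial_z - \la\lambda', z\ra\,\partial_w, \qquad \lambda'' = \Psi\lambda.\]
So (\ref{jet}) is bijective, and $\LS$ is the space of solutions of $\lambda'' = \Psi\lambda$.

\vspace{0.2cm}

{\em Step 2: the periods span $\LS$.} Let $\LV$ be the first homology of the fibres of $\A'$, with complex coefficients. The periods give a morphism $\LV \to \LS$. The Hodge subspace of $\LV$ at $\tau_0$ is $\{\lambda \mid \lambda(\tau_0) = 0\}$, and on it the Kodaira--Spencer map is $\lambda \mapsto \lambda'(\tau_0)$. The commutator of two deck transformations is the translation of $w$ by the Wronskian
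\[\{\lambda, \lambda_1\} = \la\lambda', \lambda_1\ra - \la\lambda, \lambda_1'\ra,\]
up to sign. So the Wronskian is a multiple of the Chern class of $\PB$, and its kernel $\LV_0$ is a rational sub-VHS. Let $\LV_1$ be the complement with respect to a polarization. Let $T_A = \E_0 \oplus \E_1$ be the corresponding splitting at $\tau_0$.

If $\lambda(\tau_0) = 0$, then $\{\lambda, \lambda_1\} = \la\lambda'(\tau_0), \lambda_1(\tau_0)\ra$. This has two consequences. First, the Kodaira--Spencer map of $\LV_1$ is injective, hence onto $\E_1$, and so $\E_1 \perp \E_0$. Second, the Kodaira--Spencer map of $\LV_0$ vanishes, so $\LV_0$ has finite monodromy. For $\lambda, \lambda_1 \in \LV_0$ the section $\omega(v_\lambda, v_{\lambda_1}) = \la\lambda, \lambda_1\ra\,\partial_\tau$ of $L$ is therefore single valued and holomorphic on a quasi-\'etale cover of $X$. As $L = f^*T_B$, it is zero. So $\E_0$ is orthogonal to all of $T_A$. We conclude $\LV_0 = 0$ and $\LV \simeq \LS$.

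\vspace{0.2cm}

{\em Step 3: descent to $B$.} By Selberg's lemma we may assume that the monodromy group of $\LS$ on $X_{\reg}$ is torsion free. Let $X_b$ be a general fibre of $X_{\reg} \to B$. A subgroup of finite index in $\pi_1(X_b)$ acts trivially on $\LS$ by Step~2, so the whole group does. All fibres are generically reduced, so the sequence
\begin{equation} \label{nori}
 \pi_1(X_b) \longrightarrow \pi_1(X_{\reg}) \longrightarrow \pi_1(B) \longrightarrow 1
\end{equation}
is exact \cite[Lemma~1.5]{No}. Thus $\LS$ descends to $B$. After an \'etale cover of $B$, the lattice and the polarization descend too.

Every fibre contains a point with $e \ne 0$. Along a local section of $f$ through such a point, the kernel of the evaluation $\LS \otimes \O \to e^\perp/e$ extends the Hodge subbundle. It remains polarized by the maximum principle. Since (\ref{jet}) is bijective, the Kodaira--Spencer map is an isomorphism at every point of $B$.

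By Viehweg and Zuo \cite[\S 1]{VZ}, such a VHS is a tensor product $\mathbb L \otimes \mathbb U$, where $\mathbb L$ is the uniformizing VHS of rank two and $\mathbb U$ is unitary. So the solutions of $\lambda'' = \Psi\lambda$ are the functions $C(\tau)(a + b\tau)$ with $a, b \in \KC^{n-2}$, for some invertible matrix $C(\tau)$. Evaluating the equation at a zero of $a + b\tau$ gives $C' = 0$. Hence $\Psi = 0$.
\end{proof}

\begin{proposition} \label{kappa1}
If $0 < \kappa < n$, then $X$ is a quasi-\'etale quotient of a Kuga join.
\end{proposition}

\begin{proof}
We show that the cover $X$ reached in Lemma~\ref{flat} is a Kuga join. Its structure is flat. An element of the holonomy group $\Gamma$ fixes $\partial_w$ and acts on $\tau$ through $\pi_1(B)$. Composed with a map (\ref{sl2}), it becomes an isometry of $\omega_0$ fixing $\tau$ and $\partial_w$. So $\Gamma$ lies in the Jacobi group.

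By (\ref{nori}), the kernel $\Lambda$ of $\Gamma \to \pi_1(B)$ is the image of $\pi_1(X_b)$. It acts trivially on $\LS$, so it consists of Heisenberg transformations. It contains the deck group of a fibre of $\PB \to B'$ with finite index. Hence $M = \Gamma\backslash\J_n$ is a $\KC^*$-bundle over a smooth family of tori $\A \to B$. Let $p: \bar M \to \A$ be the $\PN_1$-bundle.

By Proposition~\ref{toric}, the universal cover of a large open subset of $X_b$ is a large open subset of $\{\tau\} \times \KC^{n-1}$, and the developing map is the inclusion. So the developing map embeds a dense open subset of $X$ into $M$. By Lemma~\ref{recog}(c) it embeds $X_{\reg}$. Over a Zariski open subset of $B$, the inverse extends to a morphism $\bar M \to X$, because it becomes the morphism $\mu$ on the finite cover $Z$. The remaining fibres of $\bar M \to B$ are irreducible and meet $X_{\reg}$. By Levi's extension theorem $\bar M \dashrightarrow X$ is bimeromorphic. Its exceptional divisors are $E_0$ and $E_\infty$.

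Let $\bar H$ be the pull-back to $\bar M$ of an ample divisor on $X$, and let $H_0, H_\infty$ be its restrictions to $E_0, E_\infty \simeq \A$. Then
\[\bar H \sim p^*H_0 + dE_\infty \sim p^*H_\infty + dE_0\]
with $d > 0$. On a general fibre of $\A$, both $H_0$ and $H_\infty$ are semiample and degenerate, and their sum is ample (see the proof of Lemma~\ref{polytope}). In a smooth family of tori these properties extend to all fibres. So $\A$ is projective and $\bar H$ is semiample over $B$. A curve in a fibre of $\bar M \to B$ which meets $M$ has positive $\bar H$-degree. Hence $\bar H$ contracts $\bar M$ to a Kuga join. This is isomorphic to $X$ in codimension one, with matching relatively ample divisors, so it equals $X$.
\end{proof}

\subsection{Ample Canonical Divisor}
Now let $K_X$ be ample, and put $U = X_{\reg}$. Here $\pi: Y \to X$ denotes a log resolution which is an isomorphism over $U$, with $Y \setminus U = \sum D_j$ and discrepancies $a_j \ge -1$. By Berman and Guenancia \cite{BG}, $U$ has a unique K\"ahler--Einstein metric $\eta$ which extends to a current of full Monge--Amp\`ere mass in $c_1(\pi^*K_X)$. Such a current has zero Lelong numbers \cite{DDL}.

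\begin{lemma} \label{bochner}
$(U, \eta, \omega)$ is locally isomorphic to $\D_n$ with its invariant metric and its standard conformal structure.
\end{lemma}

\begin{proof}
We use the approximation of \cite[\S 2]{Gu}. Fix a K\"ahler form $\alpha$ on $Y$, and sections $s_j$ of $\O(D_j)$ defining $D_j$, with smooth hermitian metrics. Dividing these metrics by $|s_j|^2 + \varepsilon^2$ gives metrics whose curvature satisfies
\[\theta_{j,\varepsilon} \ge -C\chi_{j,\varepsilon}\,\alpha, \qquad \chi_{j,\varepsilon} = \varepsilon^2/(|s_j|^2 + \varepsilon^2).\]
For $t, \varepsilon > 0$ there is a K\"ahler metric $\eta_{t,\varepsilon} \in c_1(\pi^*K_X) + t[\alpha]$, with complete cusps along the $D_j$ with $a_j = -1$ and smooth elsewhere, such that
\[{\rm Ric}\,\eta_{t,\varepsilon} = -\eta_{t,\varepsilon} + t\alpha - \sum\nolimits_{a_j > -1} a_j\theta_{j,\varepsilon}.\]
For fixed $t$ one has $\int\chi_{j,\varepsilon}\,\alpha \wedge \eta_{t,\varepsilon}^{n-1} \to 0$ as $\varepsilon \to 0$. If $\varepsilon \to 0$ and then $t \to 0$, the metrics converge to $\eta$ smoothly on compact subsets of $U$ (\cite{BG}, \cite{Gu}). Since $D_j \cdot (\pi^*K_X)^{n-1} = 0$, the $L^1$-norms of $t\alpha$ and $\theta_{j,\varepsilon}$ with respect to $\eta_{t,\varepsilon}$ tend to zero in this limit.

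Twist the tensor $u$ of (\ref{tensor}) by a large multiple of $\sum D_j$, so that it vanishes to high order along this divisor. Scalars act trivially on the tensor bundle, so the term $-\eta_{t,\varepsilon}$ does not contribute to the Bochner formula. We get
\[\Delta\log(1 + |u|^2) \ge \frac{|\nabla u|^2}{(1 + |u|^2)^2} - C\Big(|t\alpha| + \sum|\theta_{j,\varepsilon}|\Big).\]
The left hand side has integral zero. In the limit, $u$ is parallel for $\eta$.

So the curvature of $\eta$ takes values in $\mathfrak{co}(n)$. By the K\"ahler symmetry it lies in the first prolongation of $\mathfrak{co}(n)$, that is,
\[R(x, \bar y)z = \rho(x, \bar y)z + \rho(z, \bar y)x - g(x, z)\,g^{-1}\rho(\cdot, \bar y).\]
Taking traces shows that $\rho$ is a nonzero constant multiple of $\eta$. Hence $R$ is parallel. Diagonalize $g$ with positive entries in a unitary frame. If there were two different entries, $U$ would split locally as a product. But the formula gives $R(x, \bar x)z \ne 0$ for $x, z$ in different factors. So all entries are equal, and $R$ is the curvature tensor of the Lie ball.
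\end{proof}

\begin{lemma} \label{kltpoint}
Suppose that the conformal structure of a variety develops into $\D_n$. Then a neighbourhood of any klt point has a smooth quasi-\'etale cover, on which the developing map is an open embedding into $\D_n$.
\end{lemma}

\begin{proof}
The local fundamental group of the regular locus is finite \cite{Br}. On the corresponding cover the developing map is single valued and bounded. It extends, with values in $\D_n$ by the maximum principle. The coordinate fields of $\KC^n$ extend as well, and they satisfy $\partial_i(z_j) = \delta_{ij}$. So they are independent at every point. Vector fields are tangent to the singular locus, which is therefore empty.
\end{proof}

\begin{proposition} \label{ample}
If $K_X$ is ample, then $X$ is the Baily--Borel compactification of $\Gamma\backslash\D_n$, for a lattice $\Gamma$ acting freely in codimension one.
\end{proposition}

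\begin{proof}
Let $\Gamma \subset {\rm Aut}(\D_n)$ be the holonomy group. By Kashiwara \cite{Ka}, a local system which is quasi-unipotent in codimension one on a manifold is quasi-unipotent along every disc. We apply this to the direct image under a finite map $X \to \PN_n$, and find that the monodromy around each $D_j$ is quasi-unipotent. It suffices to treat the cover of $X$ given by a neat normal subgroup of finite index; by uniqueness, $\eta$ pulls back to its K\"ahler--Einstein metric. So we may assume that $\Gamma \subset SO(2, n)$ is torsion free, with unipotent local monodromies $\exp N_j$.

We shall prove that $\eta$ is complete. Then $U = \Gamma\backslash\D_n$ has finite volume, and $\Gamma$ is arithmetic by Margulis' theorem. The set $U$ is large both in $X$ and in the Baily--Borel compactification. Both have ample canonical divisor, so they coincide.

\vspace{0.2cm}

{\em Step 1: limits.} The developing map is the period map of a real VHS $(V, \la\,,\ra)$ of weight two with $h^{2,0} = 1$. Let $\mathcal F$ be the canonical extension of $F^2$ to $Y$. On $U$ we have $\mathcal F^{\otimes n} = K_U$ isometrically. The Hodge metric also has zero Lelong numbers, so $\mathcal F^{\otimes n} = \pi^*K_X$.

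For $y \in Y$ let $N_y$ be the sum of the $N_j$ with $y \in D_j$, and let $\sigma$ be a local generator of $\mathcal F$. By \cite{Sch} and \cite{CKS}, the Hodge norm of $N_j$ tends to zero along $D_j$, and there are three types of points. (The indices below run over the components through $y$.)
\begin{itemize}
\item[I.] $N_y = 0$. All $N_j$ vanish, and the period map extends to $y$.
\item[II.] $N_y \ne 0 = N_y^2$. All $N_j$ are nonnegative multiples of $N_y$, and $I = {\rm im}\,N_y$ is a real isotropic plane. Near $y$, the vector $N_y\sigma$ defines a holomorphic map $\tau$ to a half plane in $\PN(I_{\KC})$, and $|\la N_y\sigma, \bar\sigma\ra|$ is continuous and positive.
\item[III.] $N_y^2 \ne 0$. All $N_iN_j$ are nonnegative multiples of $N_y^2$, and $N_jN_y \ne 0$ if $N_j \ne 0$. The function $\la N_y^2\sigma, \sigma\ra$ is a holomorphic unit near $y$.
\end{itemize}
If $D_j$ is generically of type II, then ${\rm im}\,N_j$ is a VHS of weight one on its type II locus. Its period map is $\tau$, and its extended Hodge bundle is $N_j\mathcal F \simeq \mathcal F|_{D_j}$. Its monodromy along a disc through a point of type III is unipotent and nontrivial.

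\vspace{0.2cm}

{\em Step 2: the fibres of $\pi$.} Let $x \in X \setminus U$. Take for $\sigma$ a root of a local generator of a multiple of $K_X$ at $x$. Let $C$ be a curve in $\pi^{-1}(x)$, so that $\deg\mathcal F|_C = 0$. If $C$ is generically of type I or II, the period map or $\tau$, respectively, is constant on $C$. There is then no nontrivial unipotent monodromy, so all points of $C$ have the same type. In type II, $\log|\la N_j\sigma, \bar\sigma\ra|$ is harmonic on $C$, hence constant, for each $D_j \supset C$ with $N_j \ne 0$. In type III, $|\la N^2\sigma, \sigma\ra|$ is constant on $C$, where $N$ is the sum of the $N_j$ with $D_j \supset C$.

The fibre is connected, so $x$ has a well defined type. In type I the volume form $\eta^n$ is bounded on $Y$ near the fibre, and so are its potentials. Then $x$ is klt, hence smooth by Lemma~\ref{kltpoint}, which is absurd. In types II and III, the germs
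\[N_y\big/|\la N_y\sigma, \bar\sigma\ra(y)| \qquad \mbox{and} \qquad N_y^2\big/|\la N_y^2\sigma, \sigma\ra(y)|,\]
respectively, are locally constant along the fibre. They glue to a flat section $\phi \ne 0$ of ${\rm End}\,V$ on the regular part of a neighbourhood of $x$. Its Hodge norm $|\phi|$ tends to zero at $x$. Since $\phi$ is flat, $\log|\phi|$ has bounded gradient with respect to $\eta$. So no path of finite length in $U$ converges to $x$.

\vspace{0.2cm}

{\em Step 3: completeness.} Suppose that a path of finite length leaves every compact subset of $U$. We show that it converges in $X$, contradicting Step~2.

On a closed stratum of type III, $\la N^2\sigma, \sigma\ra$ trivializes $\mathcal F^{\otimes 2}$. So $X$ has only finitely many points of type III. The set of accumulation points of the path is connected, so we are done unless it contains a point $x$ of type II.

Let $D_j$ be generically of type II. The extension of ${\rm im}\,N_j$ to $D_j$ has a flat logarithmic connection with nilpotent residues, so its Chern classes vanish. It has rank two and contains $\mathcal F|_{D_j}$ as a subbundle. Hence $c_1(\mathcal F|_{D_j})^2 = 0$ and $\dim\pi(D_j) \le 1$. If $\pi(D_j)$ is a curve, then $\tau$ is not constant on $D_j$.

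As $\tau$ is constant along the fibres of $\pi$, the hyperbolic distance $\delta$ from $\tau$ to $\tau(x)$ is a well defined continuous function near $x$. By the Schwarz lemma it is Lipschitz for $\eta$. By the last paragraph, $x$ is an isolated zero of $\delta$ in $X \setminus U$. So $x$ has arbitrarily small neighbourhoods on whose boundary $\delta + |\phi|$ has a positive lower bound. This function is Lipschitz and tends to zero at $x$. Having finite length, the path eventually stays in each of these neighbourhoods.
\end{proof}

%%%%%%%%

\section{Proof of the Main Theorem}

\subsection{Mori Fibrations}

\begin{proposition} \label{mori}
Let $X$ be projective and log canonical with a conformal structure. Let $X \to B$ be a fibration with $\dim B < n$ and $-K_X$ relatively ample. Then the structure is flat with finite holonomy.
\end{proposition}

\begin{proof}
Let $F$ be a general fibre. We take slopes on the large open subset $F \cap X_{\reg}$, with respect to an ample divisor. By Ou \cite{Ou}, the tangent sheaf of a $\KQ$-factorial log canonical pair with nef anti-log canonical divisor has no quotient of negative degree on a movable class. Applied to a dlt model of $F$, this gives $\mu_{\min}(T_F) \ge 0$.

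Let $\G_1$ be the maximal destabilizing subsheaf of $\G|_F$. The second fundamental form $T_F \otimes \G_1 \to \G|_F/\G_1$ vanishes for slope reasons. So $\G_1$ has a connection, and its degree is zero. Hence $\G|_F$ is semistable of degree zero, and all slopes of its quotient $T = T_X|_F$ are nonnegative.

Let $T^+ \subset T$ be the part of the Harder--Narasimhan filtration with positive slopes. It lies in $T_F$, because the normal bundle of $F$ is trivial. The slopes of $T$ are symmetric under $s \mapsto \deg L - s$, and $\deg L > 0$. So $T^+$ has rank at least $n/2 > 1$.

Suppose $T^+ \ne T$. Then $\mathcal N = (T/T^+)^* \subset \G^1|_F$ has degree zero, and the second fundamental form $T^+ \otimes \mathcal N \to \G|_F/\mathcal N$ vanishes. So the right hand side of (\ref{bracket}) is zero for $v \in T^+$ and $\xi \in \mathcal N$. As $\xi(v) = 0$, every $v \in T^+$ is proportional to $g^{-1}(\xi)$. This contradicts the bound on the rank.

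Hence $T^+ = T$, so $F = X$ and $\mu_{\max}(\Omega_X^1) < 0$. The curvature of $\nabla$ is a section of $\Omega_X^2 \otimes \G$, so it vanishes. Moreover $X_{\reg}$ has no symmetric differentials. By \cite[Theorem~D]{BDDM}, a smooth quasi-projective variety whose fundamental group has an infinite linear image carries a nonzero logarithmic symmetric differential. So the holonomy is finite.
\end{proof}

\subsection{Conclusion}
Let $X \dashrightarrow X'$ be as in Theorem~\ref{MMP}. The conformal structure passes to $X'$.

If $X'$ has a Mori fibration, we are in case (1) by Proposition~\ref{mori} and Lemma~\ref{recog}(a). Otherwise $K_{X'}$ is semiample, of Iitaka dimension $\kappa$. If $\kappa = 0$, we are in case (2) by Corollary~\ref{kappa0} and Lemma~\ref{recog}(b).

Let $\kappa > 0$. If $\kappa = n$, replace $X'$ by its canonical model. By Propositions~\ref{kappa1} and~\ref{ample}, $X'_{\reg}$ is a large open subset of $\Gamma\backslash\Omega$, where $\Omega$ is $\J_n$ or $\D_n$. (The full holonomy group $\Gamma$ preserves $\Omega$, which is the interior of the closure of the developed image.) By Lemma~\ref{recog}(c), $X_{\reg}$ embeds in $\Gamma\backslash\Omega$ too. So $X \dashrightarrow X'$ contracts no divisor and is an isomorphism in codimension one.

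For $\kappa = n$ this is case (3). If in addition $X$ is klt, Lemma~\ref{kltpoint} gives a finite birational morphism $X \to \Gamma\backslash\D_n$, which is an isomorphism.

For $0 < \kappa < n$ it remains to show that $K_X$ itself is semiample, since then Proposition~\ref{kappa1} gives case (4). After a quasi-\'etale cover, $X$ is isomorphic in codimension one to a Kuga join over a curve $B$ of genus at least two. Let $\pi: (Y, E) \to X$ be a dlt model. As $Y$ has rational singularities, the map $f: Y \dashrightarrow B$ is a morphism. It is constant on each $G_i$, for otherwise $f^*K_B$ would destabilize $\T^*|_{G_i}$, against Lemma~\ref{semistable}. We have
\[\pi^*K_X \sim_{\KQ} f^*N + D\]
with $N$ ample on $B$ and $D$ supported on $E$. Then $D$ has degree zero on all $G_i$, and Lemma~\ref{negativity}, applied to $\pm D$, gives $D = 0$. So $K_X$ is semiample.

Kuga joins are not klt, hence neither are their quasi-\'etale quotients. This proves the Theorem and Corollary~1. \qed

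\begin{remark} \label{sharp}
The assumption on the singularities cannot be dropped. Let $M$ be a smooth compact quotient of $\D_n$ containing a smooth connected totally geodesic divisor $D$; suitable arithmetic quotients have one. The normal bundle of $D$ is negative, and $K_M + nD$ is torsion on a tubular neighbourhood of $D$. So $D$ contracts to a point of a variety $X$ with $K_X$ $\KQ$-Cartier, and its discrepancy is $-n$. By the Nakai criterion $K_X$ is ample. If $X$ were in our list, it would equal a Baily--Borel compactification and be log canonical.
\end{remark}

%%%%%%%%%%%%%%%%%

\section{Kuga Joins}

\begin{proof}[Proof of Corollary~2]
We first construct a Kuga join of dimension $n = 2l+2$ for each $l \ge 2$. Let $\mathfrak o$ be a maximal order in an indefinite quaternion division algebra over $\KQ$, embedded in $M_2(\KR)$. Let $\Gamma_0$ be a torsion free subgroup of finite index in the units of norm one. The quotient $B$ of the upper half plane by $\Gamma_0$ is compact. The periods
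\[\lambda_x(\tau) = x\binom{\tau}{1} \in \KC^2, \qquad x \in \mathfrak o,\]
define the family $\A_1 \to B$ of false elliptic curves.

Choose $\rho \in 2\mathfrak o$ with $\tr\,\rho = 0$ and $\rho^2 < 0$. The form $q(a, b) = \det(\rho a, b)$ on $\KC^2$ is symmetric and nondegenerate. Its Wronskian is
\[q(\lambda_x', \lambda_y) - q(\lambda_x, \lambda_y') = \tr(\bar y\rho x),\]
where $\bar y$ is the quaternion conjugate. This form takes even values, and up to sign it is the usual polarization of $\A_1$. Hence the maps (\ref{heis}), formed with $q$, with $\lambda = \lambda_x$ and with $c \in \KZ$, are a group. It is normalized by $\Gamma_0$ acting through (\ref{sl2}). The quotient by the semidirect product is the $\KC^*$-bundle of a line bundle $P$ on $\A_1$. Replacing $\rho$ by $-\rho$ if necessary, we may assume that $P$ is relatively ample.

Now do the same on $\KC^{2l}$, with the lattice $\mathfrak o^l$ and the form
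\[\la\,,\ra = q \oplus \dots \oplus q \oplus (-q).\]
Then $\A$ is the $l$-fold fibre product of $\A_1$ over $B$, and $M = \Gamma\backslash\J_n$ is the $\KC^*$-bundle of $H_0 \otimes H_\infty^{-1}$, where
\[H_0 = {\rm pr}_1^*P \otimes \dots \otimes {\rm pr}_{l-1}^*P, \qquad H_\infty = {\rm pr}_l^*P.\]
The tautological bundle on $\bar M = \PN(H_0 \oplus H_\infty)$ is semiample over $B$. The resulting morphism embeds $M$ and contracts the two sections onto the $(l-1)$-fold fibre product of $\A_1$ and onto $\A_1$. Its image is a Kuga join, namely the fibrewise join of these two families.

\vspace{0.2cm}

Conversely, let $0 < \kappa(K_X) < n$. By \S 4.2 we are in the situation of \S 3.2. In the proof of Proposition~\ref{kappa1}, the forms $c_1(H_0)$ and $c_1(H_\infty)$ are degenerate on the fibres and have positive definite sum. So the kernel of $c_1(H_0)$ is a proper nonzero rational sub-VHS of $\LS$, and it has a complement. As $\LS$ has rank $2(n-2)$, it suffices to show that the rank of any nonzero rational summand $\LV$ of $\LS$ is divisible by four. This is part of the description of such families in \cite{VZ}, and we recall the argument.

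The connected algebraic monodromy group $G$ of $\LV$ is semisimple over $\KQ$. Since $\LS = \mathbb L \otimes \mathbb U$, the group $G_{\KR}$ is isogenous to the product of $SL(2, \KR)$ and a compact group. The monodromy is integral, so no $\KQ$-factor of $G$ is compact. Hence $G$ is isogenous to the norm one group of a quaternion algebra over a totally real field, of degree $d$ say. One simple factor of $G_{\KC}$ acts on $\LV$ by a multiple of the standard representation. By Galois conjugation all $d$ factors do, so $2^d$ divides the rank. If $d = 1$, the algebra is a division algebra because $B$ is compact. It acts on $\LV_{\KQ}$, and the rank is again divisible by four.
\end{proof}

%%%%%%%%%%%%%%%%%%

\end{document}
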